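# Embeddings of affine $d$–folds into $(2d+1)$–space

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Kaliman, Nori and Srinivas, any two closed embeddings of a smooth affine variety $X$ of dimension $d$ into $\mathbb C^n$ differ by a polynomial automorphism as soon as $n\ge 2d+2$. We show that this bound is sharp for every $d$, and for $d\ge3$ we determine exactly when it can be lowered. The embedding of $X$ into $\mathbb C^{2d+1}$ is unique if and only if the Chow group of zero-cycles of $X$ vanishes. Otherwise there is a continuum of inequivalent embeddings, although all of them are equivalent holomorphically. The proofs have parallels in topological coincidence theory.

## 1 Introduction and statement of results

Koschorke [Ko] studies pairs of maps through the bordism class of their coincidence locus, decorated with additional data. He describes how this class behaves when the maps are lifted along a fibration [Ko, §4], and he treats selfcoincidences by comparing the configuration space with the tangent directions along the diagonal [Ko, §5]. In this paper we study a uniqueness problem in affine algebraic geometry in which similar structures appear.

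The ground field is $\mathbb C$. Let $X$ be a smooth connected affine variety of dimension $d\ge1$. An *embedding* is a closed algebraic embedding. Two embeddings $f,f'\colon X\to\mathbb A^n$ are *equivalent* if $f'=\Phi\circ f$ for a polynomial automorphism $\Phi$. They are *tamely equivalent* if $\Phi$ can be composed of affine maps and *shears*, ie maps which add to one coordinate a polynomial in the others. We want to determine

$$e(X,n):=\#\{\text{equivalence classes of embeddings } X\to\mathbb A^n\}. \tag{1.1}$$

**1.2 Theorem** (Kaliman [Ka1], Nori and Srinivas [Sr]). *If $n\ge 2d+2$, then $e(X,n)=1$.*

Every $X$ embeds already into $\mathbb A^{2d+1}$.

**1.3 Question.** Is the bound in 1.2 sharp? For which $X$ is $e(X,2d+1)=1$?

Kaliman [Ka2] proved that any two embeddings into $\mathbb A^{2d+1}$ differ by a *holomorphic* automorphism. So no topological or analytic invariant can separate them. Inequivalent embeddings were known in smaller codimension (eg Jelonek [Je2]) and over the reals (Shastri [Sh]). For $X=\mathbb A^1$ the question is Abhyankar's problem on lines in 3–space; see [WW] and [FD] for recent motivic approaches. We know of no smooth connected complex variety in the literature with $e(X,2d+1)>1$.

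A finite map $f$ is an embedding precisely if the pair $(f\circ\mathrm{pr}_1,f\circ\mathrm{pr}_2)$ is coincidence free on $X\times X-\Delta$ and on the tangent directions along the diagonal $\Delta$. Write $f=(g,h)$ and view it as a lifting of $g\colon X\to\mathbb A^{2d}$. For generic $g$ the coincidence locus downstairs consists of finitely many *nodes* $\{p,q\}$. The lifting decorates each node with the displacement $h(p)-h(q)$ in the fibre. Two liftings $(g,h)$, $(g,h')$ determine the class

$$\omega=\sum_{\text{nodes }\{p,q\}}(p+q)\otimes\frac{h(p)-h(q)}{h'(p)-h'(q)}\ \in\ A_0(X,K_1). \tag{1.4}$$

Here $A_0(X,K_1)$ is the group of zero-cycles with coefficients in $\mathbb C^*$, modulo reciprocity along curves. It is analogous to the bordism group.

Let $CH_0(X)$ denote the Chow group of zero-cycles. The following two results answer the first part of 1.3 for all $d$, and the second part for $d\ge3$. (The proofs are completed in Section 6.)

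**1.5 Theorem.** *If $CH_0(X)\ne0$, then $e(X,2d+1)=2^{\aleph_0}$. More generally, $e(X\times\mathbb A^j,\,2d+1+j)=2^{\aleph_0}$ for all $j\ge0$.*

**1.6 Theorem.** *If $d\ge3$ and $CH_0(X)=0$, then any two embeddings $X\to\mathbb A^{2d+1}$ are tamely equivalent.*

| Condition | $CH_0(X)=0$ | $CH_0(X)\neq0$ |
|---|---|---|
| 1) $n\ge 2d+2$ | $1$ | $1$ |
| 2) $n=2d+1$, $d\ge3$ | $1$ | $2^{\aleph_0}$ |
| 3) $n=2d+1$, $d\le2$ | not decided here | $2^{\aleph_0}$ |

**1.7 Table.** The values of $e(X,n)$. The first row is 1.2.

**1.8 Example.** Let $\bar X$ be a smooth projective compactification of $X$.

If $\bar X$ is uniruled, then every point of $X$ lies on a rational curve which meets the boundary. Hence $CH_0(X)=0$.

If $\bar X$ carries a nonzero holomorphic $d$–form, then $CH_0(X)\ne0$ by the theorem of Mumford and Roitman (cf [Vo, 10.17]).

Thus every smooth affine curve of positive genus has a continuum of inequivalent embeddings into $\mathbb C^3$. For $d\ge3$, the affine part of a smooth hypersurface of degree $k$ in $\mathbb P^{d+1}$ embeds uniquely into $\mathbb C^{2d+1}$ if and only if $k\le d+1$.

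**1.9 Corollary.** *Whenever $d+2\le n\le 2d+1$, some smooth connected affine $d$–fold has a continuum of inequivalent embeddings into $\mathbb A^n$. In particular the bound in 1.2 is sharp for every $d$. In 1.6 the number $2d+1$ cannot be replaced by $2d$.*

**1.10 Remark.** Theorem 1.6 is an algebraic Whitney trick, modelled on the topological theory of embeddings (cf Haefliger [Ha]). Its essential external input is Murthy's Theorem 4.1. Exchanging coordinates one at a time is the technique of [Je1], [Ka1] and [Sr]. Algebraic versions of the writhe and of the linking number were introduced by Viro [Vi] and Lemarié-Rieusset [LR]. We do not claim that $\omega$ classifies the embeddings when $CH_0(X)\neq0$.

## 2 Nodal maps and their liftings

In this section we reduce the comparison of embeddings to the comparison of liftings of a single map. Put $A=\mathbb C[X]$ and $\delta a(p,q)=a(p)-a(q)$ for $a\in A$.

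We use two standard tools. The first is the *dimension count*. Suppose that each point of a variety $Z$ is bad only for parameters which satisfy more than $\dim Z$ independent affine linear conditions. Then a general parameter has no bad point. The second is the substitution from the proof of Noether normalization.

**2.1** (Nagata). *Let $x,y_1,\dots,y_l$ be algebraically dependent elements of a $\mathbb C$–algebra. There are integers $N_i>2$ such that, for all polynomials $\phi_i$ of degree $\le2$, the element $x$ is integral over the subalgebra generated by the $y_i+x^{N_i}+\phi_i(x)$.*

**2.2 Definition.** A finite immersion $g\colon X\to\mathbb A^{2d}$ is *nodal* if it has no triple points and if $dg(T_pX)\oplus dg(T_qX)=\mathbb C^{2d}$ whenever $p\ne q$ and $g(p)=g(q)$. These finitely many pairs $\{p,q\}$ are its *nodes*.

**2.3 Lemma.** *Let $g$ be nodal. The subalgebra $\mathbb C[g]\subset A$ consists of all $a$ such that $\delta a$ vanishes at the nodes. Hence $(g,h)$ is an embedding if and only if $\delta h$ vanishes at no node. Two liftings with the same values of $\delta h$ at the nodes differ by a shear.*

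*Proof.* Complete the finite module $A/\mathbb C[g]$ at a point of $g(X)$. If the point has one preimage, the result is zero. If it has two, the sheets are complementary coordinate subspaces in suitable formal coordinates, and $\delta$ identifies the result with $\mathbb C$. The other claims follow. ∎

**2.4 Lemma.** *For any four distinct points $p_1,q_1,p_2,q_2$ there is a nodal map which has $\{p_1,q_1\}$ and $\{p_2,q_2\}$ among its nodes.*

*Proof.* Fix an embedding of $X$. Take $2d$ general polynomials of large degree subject to $\delta a(p_i,q_i)=0$. Their leading forms are general, so the map is finite. Their differentials are unconstrained, so it is an immersion and is transverse at the two given pairs. Bertini's theorem gives transversality at all other double points.

A triple point imposes $4d>3d$ conditions, unless it contains a given pair. In that case it imposes $2d>d$ conditions on the third point. ∎

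**2.5 Proposition.** *Any two embeddings $X\to\mathbb A^{2d+1}$ are connected by finitely many steps of the following two kinds:*

(i) *composition with a tame automorphism;*

(ii) *replacement of an embedding $(g,h)$, with $g$ nodal, by an embedding $(g,h')$.*

*Proof.* Let $u_1,\dots,u_{2d+1}$ be general polynomials of degree $\le2$ in the coordinates of some embedding. Put $u^j=(u_1,\dots,u_j)$. Then $u^d$ is finite, and for all $j$:

- the scheme $D_j=\{\delta u^j=0\}\subset X\times X-\Delta$ is smooth of dimension $2d-j$, or empty;
- the tangent lines killed by $du^j$ form a set of dimension $\le 2d-1-j$;
- the triples of distinct points identified by $u^j$ form a set of dimension $\le 3d-2j$.

We connect any given embedding to $u^{2d+1}$. Suppose that it already has the form $(u^j,x,y_1,\dots,y_l)$, where $l=2d-j\ge0$. Replace $y_i$ by $y_i+x^{N_i}+\phi_i(x)$, with general $\phi_i$ of degree $\le2$, and put $g=(u^j,y)$. This map is finite if $j\ge d$. If $j<d$, it is finite for suitable $N_i$ by 2.1.

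Points identified by $g$ have distinct values of $x$, and nonzero vectors killed by $dg$ are not killed by $dx$. So a double point, a triple point and a vector in the kernel impose $l$, $2l$ and $l$ conditions on the $\phi_i$, respectively. By the dimension count, $g$ is an immersion without triple points, and none of its double points lies in $D_{j+1}$.

The double points form a general fibre of a morphism from $D_j\cap\{\delta x\neq0\}$ to $\mathbb A^l$; this is seen by varying the linear coefficients of the $\phi_i$. So they are reduced and isolated. Hence $g$ is nodal and $u_{j+1}$ separates its nodes. Replace $x$ by $u_{j+1}$ and continue. ∎

## 3 Finite homotopies and the $\omega$–invariant

In this section we show that the class 1.4 obstructs equivalence under arbitrary automorphisms of Jacobian $1$.

Following Rost [Ro], let $A_0(X,K_1)$ be the cokernel of the tame symbol map

$$\bigoplus_{\text{curves }C\subset X}K_2(\mathbb C(C))\longrightarrow\bigoplus_{p\in X}\mathbb C^*.$$

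We write $p\otimes c$ for the class of $c\in\mathbb C^*$ placed at $p$, and we use additive notation.

Let $\eta$ be a rational map from a smooth complete curve $C$ to $X$, with domain of definition $C^0$. Then $C^0\to X$ is proper. Proper push-forward, which is Weil reciprocity when $\eta$ is constant, gives

$$\sum_{t\in C^0}\eta(t)\otimes\partial_t\{a,b\}=0\qquad\text{for all }a,b\in\mathbb C(C)^*. \tag{3.1}$$

The tame symbol $\partial_t\{a,b\}$ equals $b(t)^{\operatorname{ord}_ta}$ if $b$ is a unit at $t$. It is trivial if $a(t)=1$ or $b(t)=1$.

Fix $j\ge0$ and put $V=X\times\mathbb A^j$, $n=2d+1+j$. Let $P$ be the blow-up of $X\times V$ along the graph of the inclusion $X=X\times0\subset V$. It is smooth of dimension $n-1$. Let $E$ be the exceptional divisor and put $L=\mathcal O_P(-E)$.

For a map $f\colon V\to\mathbb A^n$, the difference $\delta f(p,v)=f(p)-f(v)$ is a section of $L^{\oplus n}$. Along $E$ it is given by the differential of $f$. So it has no zeros if $f$ is an embedding.

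**3.2 Definition.** A *finite homotopy* is a map $F\colon V\times\mathbb A^1\to\mathbb A^n$, $F(v,s)=F_s(v)$, such that $(F,s)$ is finite and $F_0$, $F_1$ are embeddings.

The coincidence scheme $Z=\{\delta F=0\}\subset P\times\mathbb A^1$ of a finite homotopy is proper over $X\times\mathbb A^1$. Its image $W$ is therefore closed, and it misses $s=0$ and $s=1$. The localized top Chern class of $\delta F$ (cf [Fu, 14.1]) lies in $CH_0(Z)$. Push it to $CH_0(W)$ and apply

$$CH_0(W)\to A_0(X,K_1),\qquad (p,s)\mapsto p\otimes\frac{s}{s-1}. \tag{3.3}$$

We call the result $\omega(F)$.

The map 3.3 is well defined. Indeed, given a rational function $a$ on a curve in $W$, apply 3.1 to the complete normalization, with $b=s/(s-1)$. At a point of $C^0$ either $s=\infty$ and $b=1$, or the point lies over $W$ and $b$ is a unit.

**3.4 Proposition.** *The class $\omega(F)$ depends only on $F_0$ and $F_1$. It vanishes if $F_1=\Phi\circ F_0$ for an automorphism $\Phi$ of Jacobian $1$.*

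*Proof.* Let $F'$ be another finite homotopy with the same ends. Put
$$H=(1-\tau)F+\tau F',\qquad \theta=s(s-1)\tau(\tau-1),\qquad R=\mathbb C[V][s,\tau].$$

We first alter $H$ by multiples of $\theta$ so that $(H,s,\tau)$ becomes finite. This map is finite on the four components of $\{\theta=0\}$, so $R/\theta R$ is finite over $\mathbb C[H,s,\tau]$. Writing down integral equations modulo $\theta$ for generators of $R$, we find $r_1,\dots,r_l\in\theta R$ such that $R$ is finite over $\mathbb C[H,s,\tau,r_1,\dots,r_l]$. Since $n+1>\dim R$, the elements $r_l,H_1,\dots,H_n$ are algebraically dependent. By 2.1 we can add powers of $r_l$ to the $H_i$ and then omit $r_l$. We remove all the $r_i$ in this way.

Now the localized top Chern class of $\delta H$ pushes forward to a 1–cycle on a closed subset $\mathcal W\subset X\times\mathbb A^2$ which misses $s=0$ and $s=1$. Localized Chern classes and proper push-forward commute with Gysin restriction [Fu, 6.2, 6.4, 14.1]. So the restrictions of this cycle to $\tau=0$ and $\tau=1$ represent the classes which define $\omega(F)$ and $\omega(F')$.

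A curve on which $\tau$ is constant contributes zero to both restrictions. To any other curve in $\mathcal W$ apply 3.1 with $a=\tau/(\tau-1)$ and $b=s/(s-1)$. Points with $\tau=\infty$ or $s=\infty$ contribute nothing, and the remaining points lie over $\mathcal W$. Thus the two restrictions have the same image under 3.3. This proves the first claim.

An automorphism of Jacobian $1$ is composed of a translation, elementary matrices, and an automorphism $\Psi$ which is tangent to the identity at $0$. Using $s^{-1}\Psi(sz)$, we obtain an automorphism $(\Phi_s,s)$ of $\mathbb A^n\times\mathbb A^1$ with $\Phi_0=\mathrm{id}$ and $\Phi_1=\Phi$. The finite homotopy $\Phi_s\circ F_0$ has empty coincidence scheme. ∎

**3.5 Corollary.** *Let $g$ be nodal and let $(g,h)$, $(g,h')$ be embeddings. If $(g,h)\times\mathrm{id}_{\mathbb A^j}$ and $(g,h')\times\mathrm{id}_{\mathbb A^j}$ differ by an automorphism of Jacobian $1$, then the class 1.4 vanishes.*

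*Proof.* The linear homotopy between these maps is finite, because $g$ is finite. Its section $\delta F$ has no zeros on $E$, because $g$ is an immersion. It has one simple zero for each ordered node $(p,q)$ with $\delta h\ne\delta h'$, and there $s/(s-1)=\delta h/\delta h'$. So $\omega(F)$ is the class 1.4. ∎

## 4 Zero-cycles and curves in the configuration space

In this section we assume that $d\ge3$ and $CH_0(X)=0$. We construct the curves along which the Whitney trick will be performed.

**4.1 Theorem** (Murthy [Mu, §3]). *Let $Z$ be a smooth affine complex variety of dimension $l\ge2$. If a point $z\in Z$ has class zero in $CH_0(Z)$, then its maximal ideal is generated by $l$ elements.*

**4.2 Proposition.** *Let $p\ne q$ be points of $X$ and let $T\subset X-\{p,q\}$ be finite. There is a smooth connected closed curve $\Gamma\subset X\times X$ through $o=(p,q)$ such that:*

(i) *the two projections $\gamma_1,\gamma_2\colon\Gamma\to X$ are embeddings, and their images are disjoint and miss $T$;*

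(ii) *the maximal ideal of $o$ in $\mathbb C[\Gamma]$ is generated by one element $\zeta$;*

(iii) *the normal bundle of $\Gamma$ in $X\times X$ is trivial.*

*Proof.* We denote points of $X\times X$ by $(x,y)$. A closed subvariety is called *bifinite* if it is finite over both factors.

*Step 1: a singular bifinite curve on which $o$ is rationally trivial.* By 4.1, the ideal of $p$ has the form $(a_1,\dots,a_{d-1},a)$. For general constants $c_i$ the equations $a_i+c_ia=0$ define a smooth curve. Let $C_p$ be its component through $p$. On $C_p$ we have $\operatorname{div}a=p$.

Choose $u\in\mathbb C[C_p]$ with $u(p)\ne0$ and with poles of high order at all points at infinity. Then $u$ and $ua$ are finite maps to $\mathbb A^1$. Choose $C_q$, $b$, $v$ in the same way for $q$.

Let $\Theta\subset C_p\times C_q$ be the reduced union of the four curves
$$\phi(x)=\psi(y),\qquad \phi\in\{u,ua\},\quad \psi\in\{v,vb\}.$$
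It is bifinite, and its Zariski tangent spaces have dimension $\le2$. On the curve $\phi(x)=\psi(y)$ the divisor of $\phi$ is $\operatorname{div}\phi\times\operatorname{div}\psi$. Hence
$$o=(\operatorname{div}ua-\operatorname{div}u)\times(\operatorname{div}vb-\operatorname{div}v)$$
vanishes in $CH_0(\Theta)$. The curve $ua=vb$ is smooth at $o$, and both projections are immersive on it at that point.

*Step 2: a smooth bifinite $d$–fold containing $\Theta$.* Choose a finite map $(\pi_1,\dots,\pi_d)\colon X\to\mathbb A^d$ such that each $\pi_i$ is finite on $C_p\cup C_q$. A general linear projection will do. The image of $\Theta$ under $(\pi_i(x),\pi_i(y))$ is a plane curve which is finite over both axes. So its equation $Q_i$ has constant leading coefficient in either variable.

Let $U$ be a finite dimensional space of functions which generates the ideal of $\Theta$. Define $D\subset X\times X$ by the equations

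$$Q_i(\pi_i(x),\pi_i(y))^N+\epsilon_i(x,y)=0,\qquad \epsilon_i\in U,\quad i=1,\dots,d. \tag{4.3}$$

For large $N$ it is bifinite, whatever the $\epsilon_i$ are. To see this, consider a branch of a curve in $D$ along which $y$ is regular and $x$ has a pole. Let $k>0$ be the largest pole order of the $\pi_i(x)$. By integrality, the elements of $U$ have pole order $\le ck$, where $c$ depends only on $U$ and $\pi$. But some $Q_i^N$ has pole order $\ge Nk$. This contradicts 4.3 if $N>c$. The same argument applies with $x$ and $y$ interchanged.

Now let $N\ge2$ be large and let the $\epsilon_i$ be general. By Bertini's theorem, $D-\Theta$ is smooth of dimension $d$ and meets $\Delta$ in a finite set. At a point of $\Theta$ the differentials of the equations 4.3 are arbitrary elements of a space of dimension $\ge2d-2$. They are dependent in codimension $\ge d-1>\dim\Theta$. So $D$ is a smooth complete intersection with $\dim(D\cap\Delta)\le1$.

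Replace $D$ by its component through $o$. By Step 1, the class of $o$ in $CH_0(D)$ is zero, and neither projection has zero differential on $T_oD$.

*Step 3: the curve $\Gamma$.* By 4.1, the ideal of $o$ in $D$ has the form $(b_1,\dots,b_{d-1},\zeta)$. Define $\Gamma\subset D$ by the equations $b_i+c_i\zeta=0$. Here the $c_i$ are general in a finite dimensional space of functions on $D$ which interpolates arbitrary values at two points and arbitrary 1–jets at one point.

On $\Gamma-o$ we have $\zeta\neq0$. So $\Gamma$ is smooth by Bertini's theorem, and (ii) and (iii) hold. Since $\Gamma$ is bifinite, (i) follows from four dimension counts.

- Pairs $w\ne w'$ in $D-o$ with $\mathrm{pr}_i(w)=\mathrm{pr}_k(w')$ form a set of dimension $\le d$. Lying on $\Gamma$ imposes $2d-2>d$ conditions.
- The finitely many points of $D-o$ with a coordinate in $T\cup\{p,q\}$ are avoided. So is $D\cap\Delta$, because $1<d-1$.
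- The locus where $\ker d\,\mathrm{pr}_i$ has dimension $\ge k$ on $D$ has dimension $\le d-k$, by finiteness and Sard's theorem. So the lines in these kernels form a set of dimension $\le d-1$. Away from $o$, being tangent to $\Gamma$ imposes $2d-2$ conditions.
- The line $T_o\Gamma$ is general in $T_oD$, so it lies in neither kernel.

Finally, replace $\Gamma$ by its component through $o$. ∎

## 5 Isolating a coincidence component

In this section we keep the assumptions $d\ge3$ and $CH_0(X)=0$. We choose coordinates in which $\Gamma$ becomes an isolated component of the coincidence locus of a projection to $\mathbb A^{2d-1}$. This component can then be altered without disturbing the others.

Let $g$ be nodal and let $\{p,q\}$ be a node. Choose $\Gamma$ as in 4.2, where $T$ consists of the points of the other nodes. Put $m=2d-1$.

**5.1 Proposition.** *After composing $g$ with a tame automorphism of $\mathbb A^{2d}$ we have $g=(G,x)$, with $G\colon X\to\mathbb A^m$, such that:*

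(i) *$G\gamma_1=G\gamma_2$ is an embedding $\epsilon$ of $\Gamma$, and $x\gamma_1=0$, $x\gamma_2=\zeta$;*

(ii) *for all $t\in\Gamma$, the map $G$ is immersive at $\gamma_1(t)$ and $\gamma_2(t)$, and the two tangent images span $\mathbb C^m$;*

(iii) *$G$ is finite, and $G^{-1}(\epsilon(t))=\{\gamma_1(t),\gamma_2(t)\}$ for all $t\in\Gamma$.*

*Proof.* *Step 1: condition (i).* Let $Z$ be the curve with coordinate ring
$$\{(a_1,a_2)\in\mathbb C[\Gamma]^2\mid a_1(o)=a_2(o)\}.$$
By 2.3, the maps $g\gamma_1$ and $g\gamma_2$ define an embedding of $Z$ into $\mathbb A^{2d}$. For any embedding $\epsilon\colon\Gamma\to\mathbb A^m$, so do $(\epsilon,0)$ and $(\epsilon,\zeta)$.

General linear projections to $\mathbb A^3$ embed $Z$. After linear changes we may therefore assume that $Z$ is embedded by the first three coordinates of the former map and by the last three coordinates of the latter. Recall that $2d\ge6$. Shears in the last $2d-3$ coordinates, followed by shears in the first three, carry the former map to the latter. This gives (i).

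We now prepare the remaining steps. Identify $\Gamma$ with $\epsilon(\Gamma)$ and let $\nu$ be its normal bundle in $\mathbb A^m$. Let $\nu_i$ be the normal bundle of $\gamma_i$ in $X$. The differential $dG$ induces a map

$$\iota=(\iota_1,\iota_2)\colon\nu_1\oplus\nu_2\longrightarrow\nu \tag{5.2}$$

between bundles of rank $2d-2$. Condition (ii) says that $\iota$ is an isomorphism. It is an isomorphism at $o$, because $g$ is nodal.

By 4.2(iii), both sides of 5.2 have determinant $\Omega^1_\Gamma$. So we may regard $J=\det\iota$ as a function on $\Gamma$, with $J(o)\ne0$.

In each of the following operations we choose a new general vector $e\in\mathbb C^m$. Let $\rho\colon\mathbb A^m\to\mathbb A^m/\mathbb Ce$ be the projection. We may assume:

(a) $\rho$ embeds $\Gamma$;

(b) at no point of $\Gamma$ does $e$ lie in the image of $\iota_1$ or in the image of $\iota_2$;

(c) at no zero of $J$ does $e$ lie in the image of $\iota$.

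Condition (b) excludes a set of vectors of dimension $\le d+1<m$.

Using (a), extend $\zeta$ to a polynomial on $\mathbb A^m/\mathbb Ce$, and put $w=x\,(x-\zeta(\rho G))$. We shall use shears

$$G\longmapsto G+\psi(\rho G,x)\,e, \tag{5.3}$$

where $\psi$ vanishes along $\gamma_1$ and $\gamma_2$. They preserve (i).

*Step 2: making $\iota_1$ and $\iota_2$ fibrewise injective.* Take $\psi=w$. Then $dw=-\zeta\,dx$ along $\gamma_1$, and $dw=\zeta\,d(x-\zeta(\rho G))$ along $\gamma_2$. Nothing changes at $o$.

At any other point, let $\xi$ be a tangent vector of $X$ whose class lies in the kernel of the new $\iota_i$. By (b) we have $dw(\xi)=0$ and $dG(\xi)\in T\Gamma$. After subtracting a vector tangent to $\gamma_i$ we may assume that $dG(\xi)=0$. Then $dx(\xi)=0$ as well. Since $g$ is an immersion, $\xi=0$.

*Step 3: making $\iota$ an isomorphism.* Take $\psi=x\,\phi(\rho G)$, where $\phi$ vanishes on $\rho(\Gamma)$. By (a), $\lambda=d\phi$ is an arbitrary linear form on the bundle $\nu/e$. The effect of 5.3 is

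$$\iota_1\longmapsto\iota_1,\qquad \iota_2\longmapsto(1+\zeta\,e\otimes\lambda)\,\iota_2. \tag{5.4}$$

Both maps remain fibrewise injective.

At a zero of $J$, let $(\eta_1,\eta_2)\neq0$ lie in $\ker\iota$. Then $\iota_2\eta_2\ne0$ by Step 2, and $\iota_2\eta_2\notin\mathbb Ce$ by (b). So we can choose $\lambda$ such that, at each zero of $J$, the form $\lambda\iota_2$ is nonzero on the second components of $\ker\iota$. By (c), the operation 5.4 then lowers the dimension of the kernel at each of these points. Elsewhere it creates kernels of dimension at most $1$. After finitely many repetitions $\iota$ has corank $\le1$ everywhere.

Choose $e$ once more. Let $(\xi_1,\xi_2)$ be its image under the adjugate of $\iota$, so that
$$\iota_1\xi_1+\iota_2\xi_2=Je.$$
The section $\iota_2\xi_2$ of $\nu/e$ has no zeros. Where $J\ne0$ this follows from (b). Where $J=0$, condition (c) shows that $(\xi_1,\xi_2)$ is a nonzero element of $\ker\iota$, and the preceding paragraph applies.

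The operation 5.4 replaces $J$ by $J+\zeta\,\lambda(\iota_2\xi_2)$. Choose $\lambda$ with
$$\lambda(\iota_2\xi_2)=(J(o)-J)/\zeta.$$
The new determinant is the nonzero constant $J(o)$. This gives (ii).

*Step 4: condition (iii).* For general $e$ we have in addition:

(d) $(\rho G,x)$ is finite on $X$;

(e) only finitely many $(t,r)\in\Gamma\times X$ satisfy $G(r)-\epsilon(t)\in\mathbb Ce-0$.

Indeed, the directions of $e$ form a space of dimension $2d-2$. The part of $g(X)$ at infinity has dimension $d-1$, and $\dim(\Gamma\times X)=d+1\le2d-2$.

Take $\psi=c\,w^N$ with $N\ge2$ and $c\in\mathbb C^*$. This does not change $\iota$. By (d), the coordinate $y$ of $G$ along $e$ satisfies a monic equation over $\mathbb C[\rho G,x]$. Substitute $y=y'-cw^N$, where $y'$ is the new coordinate. For large $N$ we obtain an integral equation for $x$ over $\mathbb C[\rho G,y']$. So the new map $G$ is finite.

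Suppose that $G(r)+c\,w(r)^Ne=\epsilon(t)$. If $w(r)\neq0$, then $(t,r)$ is one of the pairs in (e), and this pair determines $c$. A general $c$ excludes this case. If $w(r)=0$, then $g(r)=g\gamma_i(t)$ for some $i$. As the curves $\gamma_i$ miss $T$, it follows that $r\in\{\gamma_1(t),\gamma_2(t)\}$. ∎

**5.5 Theorem.** *Assume that $d\ge3$ and $CH_0(X)=0$. If $g$ is nodal, then any two embeddings $(g,h)$, $(g,h')$ are tamely equivalent.*

*Proof.* We can change the values of $\delta h$ one node at a time. So we may assume that $\delta h=\delta h'$ at all nodes other than $\{p,q\}$. Arrange $g=(G,x)$ as in 5.1.

Let $B=\mathbb C[\mathbb A^m]$ and consider the finite $B$–module $M=A/\mathbb C[G]$. Up to shears, an embedding $(G,x_1,x_2)$ depends only on the classes of $x_1,x_2$ in $M$. There is a $B$–linear surjection

$$M\to\mathbb C[\Gamma],\qquad a\mapsto a\gamma_2-a\gamma_1. \tag{5.6}$$

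Complete it at a point of $\Gamma$. By 5.1(ii) and (iii), the completion of $A$ is $\hat B/I_1\times\hat B/I_2$, where the ideals $I_1,I_2$ define two smooth sheets which meet transversely along $\Gamma$. Hence $\hat M=\hat B/(I_1+I_2)$, and 5.6 becomes an isomorphism.

Thus the kernel $M'$ of 5.6 is supported away from $\Gamma$. Choose $b\in B$ with $b=1$ on $\Gamma$ and $bM'=0$. Then
$$M=M_0\oplus M',\qquad M_0=bM\cong\mathbb C[\Gamma],$$
and multiplication by $b$ is the projection onto $M_0$.

Consider the shears $x_1\mapsto x_1+bc\,x_2$ and $x_2\mapsto x_2+bc\,x_1$, for $c\in B$. They realize every elementary $2\times2$ matrix over $\mathbb C[\Gamma]$ on the $M_0$–components, and they leave the $M'$–components fixed.

The $M_0$–components of $(x,h)$ and $(x,h')$ are $(\zeta,\beta)$ and $(\zeta,\beta')$, where $\beta(o)\neq0\neq\beta'(o)$. Since $\zeta$ generates the ideal of $o$, elementary operations give
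$$(\zeta,\beta)\to(\zeta,\beta(o))\to(0,\beta(o))\to(0,1),$$
and likewise for $\beta'$. So $(g,h)$ is tamely equivalent to an embedding $(g,h'')$ in which $h''$ has $M_0$–component $\beta'$ and the same $M'$–component as $h$.

At $\{p,q\}$ we now have $\delta h''=\delta h'$. The other nodes do not lie over $\Gamma$, so $\delta$ vanishes there on $M_0$. Hence $\delta h''=\delta h=\delta h'$ at these nodes. Apply 2.3. ∎

## 6 Embeddings into $(2d+1)$–space

In this section we prove the results stated in Section 1. First we record a consequence of the theory of Mumford and Roitman.

**6.1 Lemma.** *If $CH_0(X)\ne0$, then $CH_0(X)\otimes\mathbb Q$ has infinite dimension.*

*Proof.* For $k\ge1$ and a zero-cycle $z$, the set $\{p\in X\mid k[p]=[z]\}$ is a countable union of closed subsets. This is the standard property of rational equivalence (cf [Vo, Chapter 10]), applied on a compactification, with arbitrary cycles allowed on the boundary.

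If the dimension is finite, then countably many such sets cover $X$. So one of them is all of $X$. An effective principal divisor of degree $l>0$ on a closed curve in $X$ then shows that $l[z]=0$. Hence $lk$ annihilates $CH_0(X)$.

But this group is divisible, being generated by the images of the Picard groups of smooth affine curves. So it is zero. ∎

**Proof of Theorem 1.5.** By 6.1 there are points $p_1,q_1,p_2,q_2$ whose classes in $CH_0(X)\otimes\mathbb Q$ are linearly independent. Choose $g$ as in 2.4, and put
$$\eta=\sum_{\text{nodes }\{p,q\}}(p+q).$$
For some $i$, the class of $\xi=p_i+q_i$ does not lie in $\mathbb Q[\eta]$.

Order each node. For $t\in\mathbb C^*$ choose $h_t\in A$ such that $\delta h_t=t$ at $(p_i,q_i)$ and $\delta h_t=1$ at the other nodes. Put $f_t=(g,h_t)\times\mathrm{id}_{\mathbb A^j}$.

Let $k_0\subset\mathbb C$ be a countable algebraically closed field over which $X$ and the nodes are defined. We claim that $t/t'\in k_0$ whenever $f_t$ and $f_{t'}$ are equivalent.

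Let $c$ be the Jacobian of an automorphism which carries $f_t$ to $f_{t'}$. Then $(g,c\,h_t)\times\mathrm{id}$ and $f_{t'}$ differ by an automorphism of Jacobian $1$. By 3.5,

$$\eta\otimes c+\xi\otimes(t/t')=0\quad\text{in }A_0(X,K_1). \tag{6.2}$$

This relation holds already over a subfield $K\subset\mathbb C$ which is finitely generated over $k_0$. Suppose that $t/t'\notin k_0$. Then some prime divisor on a normal projective model of $K/k_0$ defines a valuation $v$ with $v(t/t')\ne0$. Let $\kappa$ be its residue field.

The boundary homomorphism
$$A_0(X_K,K_1)\to CH_0(X_\kappa)$$
of [Ro, §3] sends $p\otimes a$ to $v(a)[p]$ for $p\in X(k_0)$. Apply it to 6.2, and embed $\kappa$ into $\mathbb C$ over $k_0$. We obtain
$$v(c)[\eta]+v(t/t')[\xi]=0\quad\text{in }CH_0(X).$$
This contradicts the choice of $\xi$, and the claim follows.

The group $\mathbb C^*/k_0^*$ has cardinality $2^{\aleph_0}$, and there are no more polynomial maps than that. ∎

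**Proof of Theorem 1.6.** Combine 2.5 and 5.5. ∎

**Proof of Corollary 1.9.** By 1.8 there is a smooth connected affine variety $Y$ of dimension $n-d-1\ge1$ with $CH_0(Y)\ne0$. Apply 1.5 to $Y$, with $j=2d+1-n$. The variety $Y\times\mathbb A^j$ has dimension $d$. For $n=2d$ it is $Y\times\mathbb A^1$, whose Chow group of zero-cycles vanishes. ∎
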